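\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Collapse for Pseudo-Relativistic Schr\"odinger Equations]
{Collapse for pseudo-relativistic Schr\"odinger equations with power-law: finite-time blow-up and ground-state thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the pseudo-relativistic Schr\"odinger equation
\[
i\partial_t\psi=\left(\sqrt{-c^2\Delta+m^2c^4}-mc^2\right)\psi-|\psi|^{p-2}\psi
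\]
in dimension $N\geq2$, including the half-wave case $m=0$. For $2+\frac2N\leq p<4$, we prove that every radial solution with negative total energy blows up in finite time, whatever its mass. We then show, for all energy-subcritical powers, that a radial $H^1$ solution can be continued as long as its $H^{1/2}$ norm stays bounded. This settles two questions left open by Bellazzini, Georgiev and Visciglia. Finally, we show that the action ground states of large frequency separate global existence from collapse in the intercritical range, and we identify the critical mass for collapse when $p=2+\frac2N$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the pseudo-relativistic Schr\"odinger equation with power-law
\begin{equation}\label{problem}\tag{$P$}
i\partial_t\psi=P_c(D)\psi-|\psi|^{p-2}\psi\quad\text{in }[0,T)\times\R^N,
\end{equation}
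where $N\geq2$, $p>2$, and $P_c(D)$ has the symbol
\[
P_c(\xi)=\sqrt{c^2|\xi|^2+m^2c^4}-mc^2 .
\]
The constants $c>0$ and $m\geq0$ are the speed of light and the particle mass. For $m=0$, \eqref{problem} is the focusing half-wave equation. By a {\sl solution} on an interval $I$ we mean a function
\[
\psi\in C\big(I;H^1(\R^N)\cap L^{2p-2}(\R^N)\big)\cap C^1\big(I;L^2(\R^N)\big)
\]
that satisfies the equation. The space $L^{2p-2}$ can be omitted if $p\leq\frac{2N}{N-1}$, or if $N\leq3$ and $p\leq4$. Solutions conserve the mass and the Hamiltonian energy
\[
\mathcal M(u)=|u|_2^2,\qquad
\mathcal H_c(u)=\frac12\int_{\R^N}P_c(\xi)|\widehat u(\xi)|^2\,d\xi-\frac1p|u|_p^p .
\]

A standing wave $e^{i\mu t}\varphi(x)$ of frequency $\mu>0$ is a critical point of the action $\mathcal S_{c,\mu}=\mathcal H_c+\frac\mu2\mathcal M$. The corresponding Nehari functional and ground-state level are
\begin{gather*}
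\mathcal N_{c,\mu}(u)=\int_{\R^N}(P_c(\xi)+\mu)|\widehat u(\xi)|^2\,d\xi-|u|_p^p,\\
d_{c,\mu}=\inf\left\{\mathcal S_{c,\mu}(u):u\in H^{1/2}(\R^N)\setminus\{0\},\ \mathcal N_{c,\mu}(u)=0\right\}.
\end{gather*}
For $2<p<\frac{2N}{N-1}$, this level is attained by a positive radial function in $H^1(\R^N)$, called an {\sl action ground state}; see \cite{ChoiSeok,CZN} for $m>0$ and \cite{FLS} for $m=0$.

The stationary theory is by now well developed. Choi and Seok \cite{ChoiSeok} proved that, for $m>0$, the ground states converge to those of the classical Schr\"odinger equation as $c\to\infty$. Uniqueness is due to Frank, Lenzmann and Silvestre \cite{FLS} for $m=0$, and the massive case is treated by Lv \cite{Lv}. Guan and Wei \cite{GuanWei}, whose work is our starting point, let $p\to2^+$ to construct ground states for the logarithm-law, and established their nonrelativistic limit and, for large $c$, their uniqueness and nondegeneracy.

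We ask what ground states determine about the evolution. For the logarithm-law, and for $p<2+\frac2N$, mass and energy control the $H^{1/2}$ norm. For $p\geq2+\frac2N$ they do not, and one expects the ground states to mark the onset of collapse. When $p<2+\frac4N$ such a collapse is a purely relativistic effect, because all $H^1$ solutions of the limiting Schr\"odinger equation are global.

For the classical equation, blow-up at negative energy was proved by Glassey \cite{Glassey} for finite variance and by Ogawa and Tsutsumi \cite{OT} for radial data. Fr\"ohlich and Lenzmann \cite{FL} proved radial blow-up for the pseudo-relativistic Hartree equation, using pointwise bounds on the Newtonian potential that have no analogue for \eqref{problem}. Boulenger, Himmelsbach and Lenzmann \cite{BHL} treated the dispersion $(-\Delta)^s$ with $\frac12<s<1$ and mass-supercritical powers, and Nguyen and Dinh \cite{ND} recently settled the mass-critical power in the same range of $s$. Both works exclude the relativistic order $s=\frac12$.

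At that order, blow-up has been obtained for the mass-critical half-wave equation near the ground-state mass. Minimal-mass solutions were constructed in \cite{KLR,GL2,GL3}. In dimension one, Park \cite{Park} proved blow-up for even data with negative energy and mass slightly above that of the ground state; see also \cite{KKP}. For general radial data, the closest result is due to Bellazzini, Georgiev and Visciglia \cite{BGV}. They showed, for $m=0$ and $2+\frac2N<p<\frac{2N}{N-1}$, that a solution on the unstable side of the ground state either blows up in finite time or exists globally and grows exponentially. To our knowledge, finite-time blow-up for \eqref{problem} was not known for any $p>2+\frac2N$.

Our first result excludes the second alternative. Define the virial functional
\[
\mathcal V_c(u)=\int_{\R^N}\frac{c^2|\xi|^2}{\sqrt{c^2|\xi|^2+m^2c^4}}|\widehat u(\xi)|^2\,d\xi-\frac{N(p-2)}{p}|u|_p^p .
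\]

\begin{theorem}[\textbf{Finite-time blow-up}]\label{result1}
Let $2+\frac2N\leq p<4$, and let $\psi$ be a radial solution of \eqref{problem} on $[0,T)$ with $\psi(0)=\psi_0$. If there is $\delta>0$ such that
\[
\mathcal V_c(\psi(t))\leq-\delta\quad\text{for all }t\in[0,T),
\]
then $T$ is bounded by a finite constant depending only on $N,p,m,c,\delta$, $\mathcal M(\psi_0)$ and $\mathcal H_c(\psi_0)$. In particular, $T<\infty$ whenever the total energy is negative, that is,
\[
\mathcal H_c(\psi_0)+\frac{mc^2}{2}\mathcal M(\psi_0)<0 .
\]
\end{theorem}

\begin{remark}
No spatial decay and no restriction on the mass are assumed. The range of $p$ contains the mass-critical and all intercritical powers. For $N\geq3$ it also contains the energy-critical power and some larger ones. We do not treat nonradial data or $p\geq4$. The exponent $4$ is mass-critical in one dimension, and from there on our estimates do not control concentration on a sphere.
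\end{remark}

The proof rests on an estimate that holds for all radial solutions. Above the mass-critical power it has the following consequence.

\begin{theorem}[\textbf{A priori bounds}]\label{result2}
Let $2+\frac2N<p<4$, and let $\psi$ be a radial solution of \eqref{problem} on $[0,T)$. If $T=\infty$, then
\[
\sup_{t\geq1}\int_t^{t+1}\Vert\psi(s)\Vert_{H^{1/2}}^2\,ds<\infty .
\]
If $T<\infty$, then for $t$ close to $T$,
\[
\frac1{T-t}\int_t^{(t+T)/2}\Vert\psi(s)\Vert_{H^{1/2}}^2\,ds\leq C(T-t)^{-\frac{(N-1)(p-2)}{4-p}} .
\]
\end{theorem}

We next consider global existence. For $2<p<\frac{2N}{N-1}$, each radial $\psi_0\in H^1(\R^N)$ generates a maximal radial solution \cite{BGV}. The local existence time depends on the $H^1$ norm, while the conservation laws can bound only the $H^{1/2}$ norm. In \cite{BGV} this gap was closed for $p<2+\frac2N$. For intercritical powers, the following statement appears there as a hypothesis.

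\begin{theorem}[\textbf{Continuation criterion}]\label{result3}
Let $2<p<\frac{2N}{N-1}$, and let $\psi$ be a maximal radial solution of \eqref{problem} on $[0,T)$. If $T<\infty$, then
\begin{equation}\label{collapse}
\limsup_{t\to T}\Vert\psi(t)\Vert_{H^{1/2}}=\infty .
\end{equation}
\end{theorem}

\begin{remark}
For $m>0$ and intercritical $p$, the radial ground states of small mass constructed in \cite{BGV} were shown there to be orbitally stable under radial $H^1$ perturbations, provided that this criterion holds. That result is now unconditional. Moreover, neither the local theory nor our proof uses the sign of the nonlinearity. Hence all radial $H^1$ solutions of the defocusing equation are global for $2<p<\frac{2N}{N-1}$.
\end{remark}

We say that a solution {\sl collapses} if $T<\infty$ and \eqref{collapse} holds. Theorems \ref{result1} and \ref{result3} together give the ground states their expected role.

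\begin{theorem}[\textbf{Dichotomy below the action ground state}]\label{result4}
Let $2+\frac2N\leq p<\frac{2N}{N-1}$, and let $\mu>0$ satisfy
\begin{equation}\label{frequency}
\nu(\nu-1)\mu\geq\frac{p}{3\sqrt3}\,mc^2,\qquad \nu=\frac{N(p-2)}2 .
\end{equation}
Let $\psi_0\in H^1(\R^N)\setminus\{0\}$ be radial with $\mathcal S_{c,\mu}(\psi_0)<d_{c,\mu}$.
\begin{enumerate}[\rm(i)]
\item If $\mathcal N_{c,\mu}(\psi_0)>0$, the solution is global and bounded in $H^{1/2}(\R^N)$.
\item If $\mathcal N_{c,\mu}(\psi_0)<0$, the solution collapses.
\end{enumerate}
In particular, a radial action ground state $\varphi$ is strongly unstable: the solution with datum $s\varphi$ is global for $0<s\leq1$ and collapses for every $s>1$.
\end{theorem}

For $m=0$, condition \eqref{frequency} always holds. For $m>0$ and $p>2+\frac2N$, it requires $\mu/(mc^2)$ to be large, which is the regime opposite to the nonrelativistic limit. At the mass-critical power there is a threshold that does not depend on $m$. Let $Q$ be the positive radial ground state of $\sqrt{-\Delta}\,Q+Q=Q^{1+2/N}$.

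\begin{theorem}[\textbf{Critical mass}]\label{result5}
Let $p=2+\frac2N$ and $m\geq0$. Every maximal radial solution with $\mathcal M(\psi_0)<c^N|Q|_2^2$ is global. Every mass larger than $c^N|Q|_2^2$ is carried by a radial solution that collapses.
\end{theorem}

We now describe the method. For $s>\frac12$, a localized virial is sublinear in the kinetic energy, and this leads to a superlinear differential inequality. For $s=\frac12$ the two quantities have the same order, so a virial localized at a fixed radius $R$ gives only exponential growth. We show that the rate of this growth is $1/R$, while the errors grow only polynomially as $R\to0$. An iteration over shrinking radii then bounds the solution on any time interval on which it exists. Radii adapted to the remaining time were used by Merle, Rapha\"el and Szeftel \cite{MRS} to bound blow-up rates for the classical equation. At the mass-critical power we use the weighted kinetic energy produced by the localization itself, in the spirit of \cite{OT,ND}.

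For Theorem \ref{result3} we start, as in \cite{BGV}, from Kato smoothing and the Brezis--Gallou\"et inequality \cite{BG}. The new ingredient is a Morawetz-type estimate at the $H^{1/2}$ level, derived from the same virial identity. It reduces the loss near the origin to a single power of the logarithm, which Gronwall's argument can absorb.

The remaining sections are arranged as follows. Section 2 sets up the extension problem and proves estimates on dyadic shells. Section 3 contains the virial estimates and the proofs of Theorems \ref{result1} and \ref{result2}. Theorem \ref{result3} is proved in Section 4, and Theorems \ref{result4} and \ref{result5} in Section 5.

\subsection*{Notation}
\begin{itemize}
\item $|\cdot|_q$ is the norm of $L^q(\R^N)$, and $\langle u,v\rangle=\re\int u\overline v\,dx$;
\item $\int$ and $\iint$ without a domain are integrals over $\R^N$ and $\R^{N+1}_+$;
\item $B_R$ is the ball of radius $R$ about the origin;
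\item $u^*$ is the Hardy--Littlewood maximal function of $u$;
\item $\delta_hu=u(\cdot+h)-u$ for $h\in\R^N$;
\item $C$ is a positive constant that may change at each occurrence.
\end{itemize}

\section{Preliminaries}

\subsection{Functional setting and extension problem}
The substitution $u(t,x)=e^{-imc^2t}\psi(t,cx)$ multiplies the functionals of Section 1 by $c^{-N}$ and replaces $(m,c)$ by $(mc^2,1)$. We therefore take $c=1$, drop the subscripts $c$ and $\mu$, and study
\begin{equation}\label{equation}
i\partial_tu=Hu-f(u),\qquad H:=\sqrt{-\Delta+m^2},\quad f(u):=|u|^{2\sigma}u .
\end{equation}
Here and below,
\[
\sigma:=\frac{p-2}2\in(0,1),\qquad b:=(N-1)\sigma,\qquad \nu:=N\sigma .
\]
Thus $p\geq2+\frac2N$ means $\nu\geq1$, and $p<\frac{2N}{N-1}$ means $b<1$. Set
\[
M:=|u|_2^2,\qquad K:=\langle Hu,u\rangle,\qquad E:=\frac12K-\frac1p|u|_p^p=\mathcal H+\frac m2M .
\]
Along a solution, $M'=2\langle u_t,u\rangle=0$ and $E'=\langle Hu-f(u),u_t\rangle=0$. We also have
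\begin{equation}\label{VE}
|u|_p^p=\frac p2(K-2E),\qquad \mathcal V(u)\leq K-\frac{2\nu}p|u|_p^p=2\nu E-(\nu-1)K .
\end{equation}
We shall use the weighted maximal inequality \cite[Chapter V]{Stein} and the Hardy--Kato inequality \cite{Herbst}:
\begin{equation}\label{hardy}
\int\frac{(u^*)^2}{|x|^\alpha}\leq C_\alpha\int\frac{|u|^2}{|x|^\alpha}\quad(0\leq\alpha<N),\qquad
\int\frac{|u|^2}{|x|}\leq C\langle\sqrt{-\Delta}\,u,u\rangle .
\end{equation}

For $u\in H^1(\R^N)$, let $U(\cdot,y):=e^{-yH}u$ be its extension, as in \cite{CZN}. It solves
\begin{equation}\label{extension}
\Delta_{x,y}U=m^2U\quad\text{in }\R^{N+1}_+,\qquad U(\cdot,0)=u .
\end{equation}
We write $\nabla U$ for the full gradient and $\nabla_xU$ for its tangential part. By Plancherel's theorem,
\begin{equation}\label{plancherel}
\iint\big(|\nabla U|^2+m^2|U|^2\big)=K,\qquad
2\iint|\nabla_xU|^2=\int\frac{|\xi|^2|\widehat u(\xi)|^2}{\sqrt{|\xi|^2+m^2}}\,d\xi .
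\end{equation}

\begin{lemma}\label{pointwise}
There is $C=C(N)$ such that
\[
y^j|\nabla^jU(x,y)|\leq Ce^{-my/2}u^*(x),\qquad j=0,1,2 .
\]
\end{lemma}

\begin{proof}
Put $z=(x,y)$. By subordination to the heat kernel, the convolution kernel of $e^{-yH}$ is
\[
\Pi(z)=C_N\,y|z|^{-N-1}\Phi(m|z|),\qquad \Phi(s)=\int_0^\infty t^{-\frac{N+3}2}e^{-\frac1{4t}-s^2t}\,dt .
\]
Since $\frac1{4t}+s^2t\geq s$, we have $|s^j\Phi^{(j)}(s)|\leq Ce^{-s/2}$. Hence $y^j|\nabla^j\Pi|\leq Ce^{-my/2}y|z|^{-N-1}$. The function $y|z|^{-N-1}$ is radially decreasing in $x$, and its integral in $x$ does not depend on $y$. Its convolution with $|u|$ is therefore at most $Cu^*$.
\end{proof}

Fix a smooth function $\eta:[0,\infty)\to[0,1]$ with $\eta=1$ on $[0,2]$ and $\eta=0$ on $[3,\infty)$. Define
\[
\widetilde\eta(x,y):=\eta(3y/|x|).
\]
This cutoff equals $1$ for $y\leq\frac23|x|$, vanishes for $y\geq|x|$, and satisfies $|\nabla^j\widetilde\eta|\leq C|x|^{-j}$.

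\begin{lemma}\label{lowerorder}
Let $\phi\in C^2(\R^N\setminus\{0\})$ satisfy $|x|^j|\nabla^j\phi(x)|\leq\omega(x)$ for $j=0,1,2$, where $\omega$ is bounded. Then
\[
\int_0^\infty\left|\int\phi\,\Delta_x|U|^2\,dx\right|dy\leq C\int\frac{\omega\,(u^*)^2}{|x|}\,dx .
\]
\end{lemma}

\begin{proof}
Write $\phi=\phi\widetilde\eta+\phi(1-\widetilde\eta)$, and integrate by parts twice in the first term. By Lemma \ref{pointwise},
\[
\left|\int\phi\,\Delta_x|U|^2\,dx\right|\leq C\int_{|x|\geq y}\frac{\omega\,(u^*)^2}{|x|^2}\,dx+C\int_{|x|\leq3y/2}\frac{\omega\,(u^*)^2}{y^2}\,dx .
\]
Integration in $y$ gives the result.
\end{proof}

\subsection{Estimates on dyadic shells}
For $\rho\in2^{\mathbb Z}$, let $\Omega_\rho:=\{\rho/2<|x|<4\rho\}$, and set
\[
\kappa_u(x):=\int_0^\infty|\nabla_xU(x,y)|^2\,dy+\Big(m+\frac1{|x|}\Big)u^*(x)^2,\qquad
K_\rho:=\int_{\Omega_\rho}\kappa_u\,dx .
\]
By \eqref{hardy}, \eqref{plancherel} and $mM\leq K$,
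\begin{equation}\label{total}
\int\kappa_u\,dx\leq CK .
\end{equation}
The density $\kappa_u$ involves only the tangential gradient, because this is what the virial identity controls. The next lemma shows that it is enough.

\begin{lemma}\label{shell}
Let $u\in H^1(\R^N)$ be radial and $\rho\in2^{\mathbb Z}$. For every $\theta>0$ and $\Lambda\geq2$,
\begin{gather}
\int_{\rho\leq|x|\leq2\rho}\int_0^{|x|}\Big(|\nabla U|^2+\frac{|U|^2}{|x|^2}\Big)\,dy\,dx\leq CK_\rho,\label{shell1}\\
\int_{\rho\leq|x|\leq2\rho}|u|^{2+2\theta}\,dx\leq C_\theta\big(\rho^{1-N}K_\rho\big)^\theta\int_{\Omega_\rho}|u|^2\,dx,\label{shell2}\\
\sup_{\rho\leq|x|\leq2\rho}|u|^2\leq C\rho^{1-N}\big(K_\rho\log\Lambda+\rho\Lambda^{-1}|\nabla u|_2^2\big).\label{shell3}
\end{gather}
The constants do not depend on $u$, $\rho$, $\Lambda$ or $m$.
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty((\frac12,4);[0,1])$ with $\chi=1$ on $[1,2]$. Put $\zeta(x,y):=\chi(|x|/\rho)\eta(y/\rho)$ and
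\[
e_\pm:=|U_y|^2\pm\big(|\nabla_xU|^2+m^2|U|^2\big).
\]
Multiply \eqref{extension} by $2y\zeta^2\overline{U_y}$, take real parts and integrate. There is no boundary term at $y=0$, since $\int e_+\,dx$ is bounded in $y$. We obtain
\[
\iint\partial_y(y\zeta^2)\,e_-=-2\iint y\,\nabla_x(\zeta^2)\cdot\re\big(\overline{U_y}\nabla_xU\big).
\]
Consequently,
\[
\iint\zeta^2e_-\leq C\iint y\zeta|\nabla\zeta|e_+\leq\frac12\iint\zeta^2e_++C\iint|\nabla\zeta|^2y^2e_+ .
\]
Lemma \ref{pointwise} gives $y^2e_++|U|^2\leq C(u^*)^2$ and $m^2\int_0^\infty|U|^2\,dy\leq Cm(u^*)^2$. Since $e_+=e_-+2|\nabla_xU|^2+2m^2|U|^2$, it follows that $\iint\zeta^2e_+\leq CK_\rho$, and then
\begin{equation}\label{cutoffenergy}
\iint\big(|\nabla(\zeta U)|^2+\rho^{-2}|\zeta U|^2\big)\leq CK_\rho .
\end{equation}
This proves \eqref{shell1}.

Now regard $\zeta U$ as a function of the two variables $(|x|/\rho,y/\rho)$. Its trace is the function of one variable $v(s):=\chi(s)u(\rho s)$. By \eqref{cutoffenergy} and the trace theorem in the half-plane,
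\[
\Vert v\Vert_{H^{1/2}(\R)}^2\leq C\rho^{1-N}K_\rho .
\]
Directly from the definition of $v$, and using $|u|\leq u^*$, we also have
\[
\Vert v\Vert_{L^2(\R)}^2\leq C\rho^{-N}\int_{\Omega_\rho}|u|^2,\qquad
\Vert v'\Vert_{L^2(\R)}^2\leq C\rho^{1-N}\big(K_\rho+\rho|\nabla u|_2^2\big).
\]
Thus \eqref{shell2} and \eqref{shell3} follow from the one-dimensional inequalities
\[
\Vert v\Vert_{L^{2+2\theta}}^{2+2\theta}\leq C_\theta\Vert v\Vert_{H^{1/2}}^{2\theta}\Vert v\Vert_{L^2}^2,\qquad
\Vert v\Vert_{L^\infty}^2\leq C\Vert v\Vert_{H^{1/2}}^2\log\Lambda+C\Lambda^{-1}\Vert v'\Vert_{L^2}^2 .
\]
The first is the Gagliardo--Nirenberg inequality. The second is obtained by splitting $\int|\widehat v|\,d\xi$ at $|\xi|=\Lambda$ and applying the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Local theory}
We take two facts from \cite{BGV}. The first is stated there for $m\in\{0,1\}$, and the general case follows by scaling.

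\begin{lemma}[\cite{BGV}]\label{local}
\begin{enumerate}[\rm(i)]
\item Let $b<1$. For every radial $u_0\in H^1(\R^N)$, equation \eqref{equation} has a radial solution with $u(0)=u_0$ on an interval whose length depends only on an upper bound for $\Vert u_0\Vert_{H^1}$.
\item For $0<\epsilon<1$ and $2\leq q\leq\infty$,
\[
\big\Vert(|x|^{1-\epsilon}+|x|^{1+\epsilon})^{-1/q}e^{-it\sqrt{-\Delta}}v_0\big\Vert_{L^q(\R;L^2)}\leq C|v_0|_2 .
\]
\end{enumerate}
\end{lemma}

Given $a\in(0,1)$ and $h\in\R^N$, set
\[
W(x):=1+|x|^{-a},\qquad W_h:=W+W(\cdot+h).
\]

\begin{lemma}\label{linear}
There exist $C_0\geq1$ and $\theta_0>0$, depending only on $N,m,a$, with the following property. Let $\Lambda\geq1$, and let $J=[t_0,t_1]$ have length at most $(C_0\Lambda)^{-\theta_0}$. Suppose that $v\in C(J;H^1)\cap C^1(J;L^2)$ satisfies
\[
|i\partial_tv-Hv|\leq\Lambda W_h|v|+F_1+F_2
\]
with $F_1,F_2\geq0$. Then, with all time norms taken over $J$,
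\[
\Vert v\Vert_{L^\infty L^2}+\Vert W_h^{1/2}v\Vert_{L^2L^2}\leq C_0\Big(|v(t_0)|_2+\Vert F_1\Vert_{L^1L^2}+\Vert W_h^{-1/2}F_2\Vert_{L^\infty L^2}\Big).
\]
\end{lemma}

\begin{proof}
Choose $0<\epsilon<1-a$ and $q=2(1-\epsilon)/a>2$. Since $|J|\leq1$, Lemma \ref{local} (ii) and translation invariance give
\[
\Vert W_h^{1/2}e^{-it\sqrt{-\Delta}}v_0\Vert_{L^qL^2}\leq C|v_0|_2
\]
uniformly in $h$. We apply this estimate and its dual to Duhamel's formula. As $q'<q$, the Christ--Kiselev lemma \cite{CK} allows us to pass to the retarded integral. The quantity $S:=\Vert v\Vert_{L^\infty L^2}+\Vert W_h^{1/2}v\Vert_{L^qL^2}$ is finite by \eqref{hardy}, and $H-\sqrt{-\Delta}$ has norm at most $m$ on $L^2$. Hence
\[
S\leq C\Big(|v(t_0)|_2+\Vert F_1\Vert_{L^1L^2}+\Vert W_h^{-1/2}F_2\Vert_{L^{q'}L^2}\Big)+C\big(m|J|+\Lambda|J|^{1-2/q}\big)S .
\]
With $\theta_0=q/(q-2)$ and $C_0$ large, the last term is at most $S/2$. H\"older's inequality in time finishes the proof.
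\end{proof}

Radial $H^1$ functions satisfy $|u|^{2\sigma}\leq C\Vert u\Vert_{H^1}^{2\sigma}|x|^{-b}$ by the Strauss inequality. If $b<1$, Lemma \ref{linear} with $a=b$ applies to the difference of two radial solutions and shows that they are determined by their data. So the maximal radial solution is well defined, and its $H^1$ norm is unbounded if its lifespan is finite.

\section{Virial estimates and finite-time blow-up}

In this section $u$ is a radial solution of \eqref{equation}. Unless indicated otherwise, constants depend only on $N$ and $p$.

\subsection{Localized virial estimates}
For $R>0$, define
\[
w_R(x):=\frac{|x|}{R+|x|},\qquad X_R(x):=(1-w_R(x))\,x=\frac{Rx}{R+|x|}.
\]
The matrix $DX_R$ has radial eigenvalue $(1-w_R)^2$ and tangential eigenvalue $1-w_R$. Therefore
\begin{equation}\label{field}
|X_R|=Rw_R,\qquad |DX_R|\leq\frac{CRw_R}{|x|},\qquad \dv X_R=N-(N+1)w_R+w_R^2 .
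\end{equation}
Since $x\cdot\nabla w_R=w_R(1-w_R)$, we have for $j=0,1,2$
\begin{equation}\label{divergence}
|x|^j|\nabla^j(N-\dv X_R)|\leq Cw_R,\qquad |x|^j|\nabla^j\dv X_R|\leq C(1-w_R).
\end{equation}
Set
\[
A_R(t):=\im\int\overline u\,X_R\cdot\nabla u\,dx,\qquad D_R(t):=\int w_R\,\kappa_{u(t)}\,dx .
\]
The shells $\Omega_\rho$ have bounded overlap, and on $\Omega_\rho$ the weight $w_R$ is comparable to $w_R(\rho)=\frac{\rho}{R+\rho}$. Hence
\begin{equation}\label{sum}
\sum_{\rho\in2^{\mathbb Z}}w_R(\rho)K_\rho\leq CD_R .
\end{equation}

\begin{lemma}\label{virial}
The function $A_R$ is of class $C^1$, and
\begin{equation}\label{identity}
\begin{aligned}
A_R'={}&2\iint(1-w_R)^2|\nabla_xU|^2-\frac12\int_0^\infty\!\!\int(\dv X_R)\,\Delta_x|U|^2\,dx\,dy\\
&-\frac{p-2}p\int(\dv X_R)|u|^p\,dx .
\end{aligned}
\end{equation}
Moreover, there is $C_1\geq1$ such that
\begin{equation}\label{Abound}
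|A_R|\leq C_1RD_R\quad\text{for all }R>0 .
\end{equation}
\end{lemma}

\begin{proof}
The operator $\Gamma:=X_R\cdot\nabla_x+\frac12\dv X_R$ maps $H^1$ to $L^2$ and is skew-symmetric. Since $A_R=\langle-i\Gamma u,u\rangle$, taking difference quotients gives
\[
A_R'=2\langle-i\Gamma u,u_t\rangle=2\langle\Gamma u,Hu\rangle-2\langle\Gamma u,f(u)\rangle .
\]
As $|u|^p\in W^{1,1}(\R^N)$, integration by parts shows that $2\langle\Gamma u,f(u)\rangle=\frac{p-2}p\int(\dv X_R)|u|^p$.

For the linear term, $y\mapsto\langle\Gamma U,HU\rangle$ is continuous on $[0,\infty)$ and tends to zero at infinity. By skew-symmetry, its derivative is
\[
-\langle\Gamma HU,HU\rangle-\langle\Gamma U,H^2U\rangle=\langle\Gamma U,\Delta_xU\rangle .
\]
Since $U$ is radial in $x$, integration by parts yields
\[
-2\langle\Gamma U,\Delta_xU\rangle=\int\Big(2(1-w_R)^2|\nabla_xU|^2-\frac12(\dv X_R)\Delta_x|U|^2\Big)dx .
\]
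Both terms are integrable in $y$, by \eqref{plancherel}, Lemma \ref{lowerorder} and \eqref{hardy}. This proves \eqref{identity}.

Next put $Y:=\widetilde\eta X_R$. The function $y\mapsto\im\int\overline U\,Y\cdot\nabla_xU\,dx$ tends to $A_R$ as $y\to0$ and to zero as $y\to\infty$. Its derivative is
\[
\im\int\Big(\overline U\,Y_y\cdot\nabla_xU+2\overline{U_y}\,Y\cdot\nabla_xU-(\dv_xY)\overline UU_y\Big)dx .
\]
The field $Y$ vanishes for $y\geq|x|$, and $|Y|+|x||\nabla Y|\leq CRw_R$ by \eqref{field}. Thus
\[
|A_R|\leq CR\int w_R\int_0^{|x|}\Big(|\nabla U|^2+\frac{|U|^2}{|x|^2}\Big)dy\,dx,
\]
and \eqref{Abound} follows from \eqref{shell1} and \eqref{sum}.
\end{proof}

For the rest of this section we assume $\nu\geq1$. Define
\begin{gather*}
\gamma:=\frac b{1-\sigma}=\frac{(N-1)(p-2)}{4-p}\geq1,\qquad Z_R(t):=D_R(t)+\frac{\nu-1}2K(t),\\
\Theta(R):=|E|+mM+MR^{-1}+M^{\frac1{1-\sigma}}R^{-\gamma}.
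\end{gather*}

\begin{lemma}\label{inequalities}
For all $R>0$ and $\epsilon>0$,
\begin{equation}\label{first}
A_R'\leq\mathcal V(u)-2\iint w_R|\nabla_xU|^2+\epsilon(\nu-1)(K+2|E|)+C_\epsilon MR^{-b}D_R^\sigma+\frac{CM}R .
\end{equation}
Furthermore,
\begin{equation}\label{second}
A_R'+Z_R\leq C\Theta(R).
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{identity}, use $(1-w_R)^2\leq1-w_R$ and write $\dv X_R=N-(N-\dv X_R)$. We have $\int\Delta_x|U|^2\,dx=0$ and $w_R/|x|\leq1/R$. Hence \eqref{plancherel}, \eqref{divergence} and Lemma \ref{lowerorder} give
\[
A_R'\leq\mathcal V(u)-2\iint w_R|\nabla_xU|^2+C\int w_R|u|^p+\frac{CM}R .
\]
By \eqref{shell2} with $\theta=\sigma$, and by \eqref{sum},
\begin{equation}\label{nonlinear}
\int_{\rho\leq|x|\leq2\rho}w_R|u|^p\leq Cw_R(\rho)^{1-\sigma}\rho^{-b}D_R^\sigma\int_{\Omega_\rho}|u|^2 .
\end{equation}
If $\nu=1$, then $b=1-\sigma$, so $w_R(\rho)^{1-\sigma}\rho^{-b}\leq R^{-b}$. Summing over all $\rho$ gives
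\[
\int w_R|u|^p\leq CMR^{-b}D_R^\sigma .
\]
If $\nu>1$, let $\epsilon'>0$. We use $w_R\leq\epsilon'$ on $B_{\epsilon'R}$ and sum \eqref{nonlinear} over $\rho\geq\epsilon'R/2$. This gives
\[
\int w_R|u|^p\leq\epsilon'|u|_p^p+CM(\epsilon'R)^{-b}D_R^\sigma .
\]
In view of \eqref{VE}, we obtain \eqref{first} in both cases.

Now take $\epsilon=\frac12$ in \eqref{first}, and insert the three bounds
\begin{gather*}
\mathcal V(u)\leq2\nu E-(\nu-1)K,\qquad \iint w_R|\nabla_xU|^2\geq D_R-C(m+R^{-1})M,\\
CMR^{-b}D_R^\sigma\leq D_R+C'M^{\frac1{1-\sigma}}R^{-\gamma}.
\end{gather*}
The last one is Young's inequality, which applies because $\sigma<1$. This proves \eqref{second}.
\end{proof}

\subsection{A priori bound and blow-up}
The following proposition is the main step. It uses \eqref{Abound} and \eqref{second} at a sequence of radii tending to zero.

\begin{proposition}\label{apriori}
If $u$ is a radial solution on $[t_0-\tau,t_0+\tau]$, then
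\[
\frac1\tau\int_{t_0-\tau/2}^{t_0+\tau/2}Z_\tau(t)\,dt\leq C\Theta(\tau).
\]
\end{proposition}

\begin{proof}
Let $\epsilon_0:=2^{-\gamma-3}/C_1<1$. For $n\geq0$, set
\[
J_n:=\{t:|t-t_0|\leq(1-2^{-n-1})\tau\},\qquad R_n:=\epsilon_02^{-n}\tau,\qquad y_n:=\int_{J_n}Z_{R_n}\,dt .
\]
By \eqref{total}, $Z_R\leq CK$ for every $R$. Since $K$ is continuous on $[t_0-\tau,t_0+\tau]$, the sequence $\{y_n\}$ is bounded.

Choose a Lipschitz function $0\leq\vartheta_n\leq1$ which equals $1$ on $J_n$, vanishes outside $J_{n+1}$, and satisfies $|\vartheta_n'|\leq2^{n+2}/\tau$. Multiply \eqref{second} with $R=R_n$ by $\vartheta_n$ and integrate by parts. By \eqref{Abound},
\[
y_n\leq C\tau\Theta(R_n)+\frac{2^{n+2}}\tau C_1R_n\int_{J_{n+1}}Z_{R_n}\,dt .
\]
The coefficient of the last integral is $4C_1\epsilon_0=2^{-\gamma-1}$. Since $w_R$ decreases with $R$, we have $Z_{R_n}\leq Z_{R_{n+1}}$. Since $\gamma\geq1$, we have $\Theta(R_n)\leq C2^{\gamma n}\Theta(\tau)$. Therefore
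\[
y_n\leq C2^{\gamma n}\tau\Theta(\tau)+2^{-\gamma-1}y_{n+1},
\]
and by induction
\[
y_0\leq C\tau\Theta(\tau)\sum_{j=0}^{n-1}2^{-j}+2^{-(\gamma+1)n}y_n .
\]
Let $n\to\infty$ and use $Z_\tau\leq Z_{R_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{result1}]
Put $\Theta_1:=\Theta(1)$, and let $R\geq1$ be chosen below. Suppose that $T>(n+2)R$ for an integer $n\geq2$. Proposition \ref{apriori} with $\tau=R$ gives
\begin{equation}\label{average}
\frac1R\int_{jR}^{(j+1)R}\big(D_R+(\nu-1)K\big)\,dt\leq C\Theta_1,\qquad j=1,\ldots,n .
\end{equation}
Let $\vartheta$ be the continuous function which vanishes outside $[R,(n+1)R]$, equals $1$ on $[2R,nR]$, and is affine on the two remaining intervals. Then $\int\vartheta\,dt=(n-1)R$. By \eqref{Abound} and \eqref{average},
\[
\left|\int\vartheta A_R'\,dt\right|\leq\int|\vartheta'||A_R|\,dt\leq CR\Theta_1 .
\]
Multiply \eqref{first} by $\vartheta/R$ and integrate. Using $\mathcal V(u)\leq-\delta$, \eqref{average} and H\"older's inequality, we find
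\[
(n-1)\delta\leq C\Theta_1+n\Big(C\epsilon\Theta_1+C_\epsilon MR^{-b}\Theta_1^\sigma+\frac{CM}R\Big).
\]
Choose first $\epsilon$ and then $R$ so that the bracket is at most $\delta/2$. These choices do not depend on $n$. It follows that $n\leq2+C\Theta_1/\delta$, and hence
\[
T\leq(5+C\Theta_1/\delta)R .
\]
Finally, if $E<0$, then \eqref{VE} shows that the hypothesis holds with $\delta=2\nu|E|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{result2}]
Since $\nu>1$, we have $\Vert u\Vert_{H^{1/2}}^2\leq M+CZ_\tau$. Apply Proposition \ref{apriori} with $t_0=t+\tau/2$, taking $\tau=1$ if $T=\infty$ and $\tau=(T-t)/2$ if $T<\infty$. In the second case, $\Theta(\tau)\leq\Theta(1)\tau^{-\gamma}$ for $\tau\leq1$.
\end{proof}

\section{Continuation of radial solutions}

Throughout this section, $b<1$ and $u$ is a radial solution on $[0,T)$ such that
\begin{equation}\label{assumption}
T<\infty,\qquad\sup_{0\leq t<T}\Vert u(t)\Vert_{H^{1/2}}<\infty .
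\end{equation}
Constants may depend on $N,p,m,T$, on this supremum, and on the auxiliary exponents. Our aim is to bound $|\nabla u(t)|_2$. We first show that, on average in time, little mass lies near the origin.

\begin{lemma}\label{localmass}
For every $0\leq\alpha<2$,
\[
\int_0^T\!\!\int\frac{|u|^2+(u^*)^2}{|x|^\alpha}\,dx\,dt<\infty .
\]
\end{lemma}

\begin{proof}
Set $n(r):=\int_0^T\int_{B_r}|u|^2\,dx\,dt$. By dyadic summation and \eqref{hardy}, it suffices to prove that $n(r)\leq C_\alpha r^\alpha$ for $r\leq1$ and every $\alpha\in(1,2)$. Fix such an $\alpha$. Choose $a\in(b,1)$ with $1+a>\alpha$, and let $\theta_0$ be given by Lemma \ref{linear}. Then choose $k\geq1$ such that
\[
1+a-\frac{\theta_0}{2k}\geq\alpha .
\]

\medskip\noindent\textbf{Step 1.} We estimate $\delta_hu$ for $0<|h|\leq1$.

Put $\Lambda:=|h|^{-1/(2k)}$. Distinguishing whether or not $|u|^{2\sigma}\leq\Lambda|x|^{-b}$, we see that
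\[
|u|^{2\sigma}\leq\Lambda|x|^{-b}+\Lambda^{-k}|x|^{bk}|u|^{2\sigma(k+1)} .
\]
If $|z'|\leq|z|$, then $|f(z)-f(z')|\leq C|z|^{2\sigma}|z-z'|$ and $|z-z'|\leq2|z|$. Since $|x|^{-b}\leq W$, it follows that
\[
|\delta_hf(u)|\leq C\Lambda W_h|\delta_hu|+C|h|^{1/2}\big(G+G(\cdot+h)\big),\qquad G:=|x|^{bk}|u|^{1+2\sigma(k+1)} .
\]
Apply \eqref{shell2} with $\theta=2\sigma(k+1)$, so that $(N-1)\theta=2b(k+1)$. By \eqref{total} and \eqref{hardy},
\[
\int W^{-1}G^2\leq\int|x|^{b+2bk}|u|^{2+2\theta}\leq C\int|x|^{-b}|u|^2\leq C .
\]
Also, \eqref{assumption} gives $|\delta_hu(t)|_2\leq C|h|^{1/2}$ at every time. Any compact subinterval of $[0,T)$ can be divided into at most $C\Lambda^{\theta_0}$ intervals on which Lemma \ref{linear} applies to $v=\delta_hu$. On each of them, $\Vert W_h^{1/2}\delta_hu\Vert_{L^2L^2}^2\leq C|h|$. Summing, we obtain
\begin{equation}\label{differences}
\int_0^T\!\!\int|x|^{-a}|\delta_hu|^2\,dx\,dt\leq C|h|^{1-\frac{\theta_0}{2k}} .
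\end{equation}

\medskip\noindent\textbf{Step 2.} We pass from $\delta_hu$ to $u$.

Since $\alpha<2\leq N$, we can fix $L\geq2$ with $2^{N+1}L^{\alpha-N}\leq\frac12$. Let $r\leq1/L$. Integrate the inequality
\[
|u(x)|^2\leq2|\delta_hu(x)|^2+2|u(x+h)|^2
\]
over $(0,T)\times B_r$, and average over $h\in B_{Lr/2}$. By \eqref{differences},
\[
n(r)\leq Cr^\alpha+2(2/L)^Nn(Lr),\qquad\text{so that}\qquad
\frac{n(r)}{r^\alpha}\leq C+\frac12\frac{n(Lr)}{(Lr)^\alpha}.
\]
Hence $n(r)/r^\alpha$ is bounded along $r=L^{-j}$. Since $n$ is monotone, it is bounded on $(0,1]$.
\end{proof}

The virial identity now gives the corresponding estimate for the kinetic energy.

\begin{lemma}\label{morawetz}
For every $\epsilon\in(0,1)$ and every dyadic $\rho\leq1$,
\[
\int_0^TK_\rho(t)\,dt\leq C_\epsilon\rho^{1-\epsilon}.
\]
\end{lemma}

\begin{proof}
We use \eqref{identity} with $R=\rho$. The first integrand on its right-hand side is nonnegative, and $(1-w_\rho)^2\geq\frac1{25}$ on $\Omega_\rho$. Note that
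\[
1-w_\rho\leq\min\{1,\rho/|x|\}\leq(\rho/|x|)^{1-\epsilon}.
\]
By \eqref{divergence} and Lemma \ref{lowerorder}, the second term is bounded in absolute value by $C\rho^{1-\epsilon}\int|x|^{\epsilon-2}(u^*)^2$. By \eqref{shell2} and \eqref{total}, the third is bounded in absolute value by
\[
C\rho\int|x|^{-1}|u|^p\leq C\rho\int|x|^{-1-b}|u|^2 .
\]
Moreover, $|A_\rho|\leq C\rho$ by \eqref{Abound} and \eqref{total}. Since $1+b<2$, integration in time and Lemma \ref{localmass} yield
\[
\int_0^T\!\!\int_{\Omega_\rho}\int_0^\infty|\nabla_xU|^2\,dy\,dx\,dt\leq C_\epsilon\rho^{1-\epsilon}.
\]
The remaining part of $K_\rho$ is at most $C\rho^{1-\epsilon}\int|x|^{\epsilon-2}(u^*)^2$, and Lemma \ref{localmass} applies to it as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{result3}]
Suppose that the maximal solution satisfies \eqref{assumption}. Since $b<1$, we have $\frac{1-\sigma}\sigma>N-2$. Thus there is $a\in(0,1)$ with
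\[
\beta:=a\,\frac{1-\sigma}\sigma-(N-2)>0 .
\]
Distinguishing whether or not $|u|^{2\sigma}\leq|x|^{-a}$, we find
\begin{equation}\label{splitting}
|u|^{2\sigma}\leq|x|^{-a}+|x|^{N-2+\beta}|u|^2 .
\end{equation}
Set $\ell(t):=\log(e+|\nabla u(t)|_2^2)$. By \eqref{shell3} with $\Lambda=e+|\nabla u(t)|_2^2$,
\[
\sup_{\rho\leq|x|\leq2\rho}|u|^2\leq C\rho^{1-N}K_\rho\,\ell+C\rho^{2-N}.
\]
For $|x|\geq1$ this gives $|u|^{2\sigma}\leq1+|u|^2\leq C\ell$. For $|x|\leq1$ we insert it into \eqref{splitting}. Altogether,
\[
|u(t,x)|^{2\sigma}\leq|x|^{-a}+g(t)\ell(t),\qquad g(t):=C+C\sum_{\rho\in2^{\mathbb Z},\ \rho\leq1}\rho^{\beta-1}K_\rho(t).
\]
Lemma \ref{morawetz} with $\epsilon<\beta$ shows that $g\in L^1(0,T)$.

It follows that
\[
|\delta_hf(u)|\leq CW_h|\delta_hu|+Cg\ell\,|\delta_hu| .
\]
Fix $t_0$ so close to $T$ that Lemma \ref{linear} applies to $v=\delta_hu$ on $[t_0,t]$ for all $t<T$, with $F_1=Cg\ell|\delta_hu|$ and $F_2=0$. Use $|\delta_hu|_2\leq|h||\nabla u|_2$ on the right-hand side, divide by $|h|$, and let $h\to0$ along each coordinate axis. We obtain
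\[
|\nabla u(t)|_2\leq C|\nabla u(t_0)|_2+C\int_{t_0}^tg(s)\ell(s)|\nabla u(s)|_2\,ds .
\]
Let $\Psi(t)$ be $e$ plus the right-hand side. Then $\Psi'\leq Cg\Psi\log\Psi$, so $\log\log\Psi$ is bounded on $[t_0,T)$. Hence $u$ is bounded in $H^1(\R^N)$. By Lemma \ref{local} (i) it extends beyond $T$, which contradicts maximality.
\end{proof}

\section{Ground-state thresholds}

We use the potential-well argument of Payne and Sattinger \cite{PS} and Berestycki and Cazenave \cite{BC}. For $m>0$ the kinetic energy is not homogeneous, and we compensate for this by controlling the second derivative of the action along dilations. Conditions on this second derivative were used by Ohta \cite{Ohta} for classical Schr\"odinger equations.

\begin{lemma}\label{well}
Assume the conditions on $p$ and $\mu$ in Theorem \ref{result4}. If $u\in H^{1/2}(\R^N)$ satisfies $\mathcal S(u)<d$ and $\mathcal N(u)<0$, then
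\[
\mathcal V(u)\leq-2\big(d-\mathcal S(u)\big).
\]
\end{lemma}

\begin{proof}
Let $u^\lambda(x):=\lambda^{N/2}u(\lambda x)$ and
\[
F(\lambda):=2\mathcal S(u^\lambda)=\int\sqrt{\lambda^2|\xi|^2+m^2}\,|\widehat u|^2\,d\xi+(\mu-m)M-\frac2p\lambda^\nu|u|_p^p .
\]
Then $F'(1)=\mathcal V(u)$. As $\lambda\to0$, we have $\mathcal N(u^\lambda)\to\mu M>0$. Hence there is a largest $\lambda_0\in(0,1)$ with $\mathcal N(u^{\lambda_0})=0$, and $F(\lambda_0)\geq2d$.

For $\lambda\in[\lambda_0,1]$ we have $\mathcal N(u^\lambda)\leq0$, and therefore $|u^\lambda|_p^p\geq\mu M$. Since $\max_{s\geq0}s(1+s)^{-3/2}=\frac2{3\sqrt3}$, condition \eqref{frequency} gives
\begin{align*}
\lambda^2F''(\lambda)&=\int\frac{m^2\lambda^2|\xi|^2}{(\lambda^2|\xi|^2+m^2)^{3/2}}|\widehat u|^2\,d\xi-\frac2p\nu(\nu-1)|u^\lambda|_p^p\\
&\leq\Big(\frac{2m}{3\sqrt3}-\frac2p\nu(\nu-1)\mu\Big)M\leq0 .
\end{align*}
Thus $F$ is concave on $[\lambda_0,1]$, and
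\[
(1-\lambda_0)\mathcal V(u)\leq F(1)-F(\lambda_0)\leq-2\big(d-\mathcal S(u)\big)<0 .
\]
Since $0<1-\lambda_0<1$, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{result4}]
Along the maximal solution, $u(t)\neq0$ and $\mathcal S(u(t))=\mathcal S(u_0)<d$. By the definition of $d$, the continuous function $\mathcal N(u(t))$ never vanishes, so it keeps its sign.

If it is positive, then
\[
\Big(\frac12-\frac1p\Big)\big\langle(H-m+\mu)u(t),u(t)\big\rangle=\mathcal S(u(t))-\frac1p\mathcal N(u(t))<d .
\]
Hence $u$ is bounded in $H^{1/2}(\R^N)$, and it is global by Theorem \ref{result3}.

If it is negative, Lemma \ref{well} gives $\mathcal V(u(t))\leq-2(d-\mathcal S(u_0))$ for all $t$. Since $p<\frac{2N}{N-1}\leq4$, Theorem \ref{result1} shows that $T<\infty$, and Theorem \ref{result3} gives \eqref{collapse}.

Finally, an action ground state satisfies
\[
\mathcal N(s\varphi)=(s^2-s^p)|\varphi|_p^p,\qquad
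\mathcal S(s\varphi)=\Big(\frac{s^2}2-\frac{s^p}p\Big)|\varphi|_p^p<d\quad\text{for }s\neq1 .
\]
Thus (i) applies for $0<s<1$ and (ii) for $s>1$. For $s=1$ the solution is a standing wave.
\end{proof}

\begin{proof}[Proof of Theorem \ref{result5}]
For $p=2+\frac2N$, the sharp Gagliardo--Nirenberg inequality reads
\[
\frac2p|u|_p^p\leq\Big(\frac{|u|_2}{|Q|_2}\Big)^{2/N}\langle\sqrt{-\Delta}\,u,u\rangle,
\]
with equality for $u=Q\in H^1(\R^N)$; see \cite{FLS,BHL}. If $M<|Q|_2^2$, it yields
\[
2E\geq\Big(1-\big(M/|Q|_2^2\big)^{1/N}\Big)K .
\]
The solution is therefore bounded in $H^{1/2}(\R^N)$, and it is global by Theorem \ref{result3}.

For $s>1$, the datum $u_0=s\lambda^{N/2}Q(\lambda\,\cdot)$ has mass $s^2|Q|_2^2$. Since $H\leq\sqrt{-\Delta}+m$,
\[
2E(u_0)\leq\lambda(s^2-s^p)\langle\sqrt{-\Delta}\,Q,Q\rangle+ms^2|Q|_2^2 .
\]
This is negative for large $\lambda$. By Theorems \ref{result1} and \ref{result3}, the solution collapses. Undoing the substitution of Section 2 multiplies masses by $c^N$, which gives the stated threshold.
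\end{proof}

\begin{thebibliography}{99}

\bibitem{BGV} J. Bellazzini, V. Georgiev and N. Visciglia. Long time dynamics for semi-relativistic NLS and half wave in arbitrary dimension. \emph{Math. Ann.}, 371:707--740, 2018.

\bibitem{BC} H. Berestycki and T. Cazenave. Instabilit\'e des \'etats stationnaires dans les \'equations de Schr\"odinger et de Klein--Gordon non lin\'eaires. \emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 293:489--492, 1981.

\bibitem{BHL} T. Boulenger, D. Himmelsbach and E. Lenzmann. Blowup for fractional NLS. \emph{J. Funct. Anal.}, 271:2569--2603, 2016.

\bibitem{BG} H. Brezis and T. Gallou\"et. Nonlinear Schr\"odinger evolution equations. \emph{Nonlinear Anal.}, 4:677--681, 1980.

\bibitem{ChoiSeok} W. Choi and J. Seok. Nonrelativistic limit of standing waves for pseudo-relativistic nonlinear Schr\"odinger equations. \emph{J. Math. Phys.}, 57:021510, 2016.

\bibitem{CK} M. Christ and A. Kiselev. Maximal functions associated to filtrations. \emph{J. Funct. Anal.}, 179:409--425, 2001.

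\bibitem{CZN} V. Coti Zelati and M. Nolasco. Existence of ground states for nonlinear, pseudo-relativistic Schr\"odinger equations. \emph{Rend. Lincei Mat. Appl.}, 22:51--72, 2011.

\bibitem{FLS} R. L. Frank, E. Lenzmann and L. Silvestre. Uniqueness of radial solutions for the fractional Laplacian. \emph{Comm. Pure Appl. Math.}, 69:1671--1726, 2016.

\bibitem{FL} J. Fr\"ohlich and E. Lenzmann. Blowup for nonlinear wave equations describing boson stars. \emph{Comm. Pure Appl. Math.}, 60:1691--1705, 2007.

\bibitem{GL3} V. Georgiev and Y. Li. Blowup dynamics for mass critical half-wave equation in 3D. \emph{J. Funct. Anal.}, 281:109132, 2021.

\bibitem{GL2} V. Georgiev and Y. Li. Nondispersive solutions to the mass critical half-wave equation in two dimensions. \emph{Comm. Partial Differential Equations}, 47:39--88, 2022.

\bibitem{Glassey} R. T. Glassey. On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations. \emph{J. Math. Phys.}, 18:1794--1797, 1977.

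\bibitem{GuanWei} P. Guan and Y. Wei. Ground states for pseudo-relativistic Schr\"odinger equations with logarithm-law: qualitative properties and nonrelativistic limit. arXiv:2609.30516, 2026.

\bibitem{Herbst} I. W. Herbst. Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$. \emph{Comm. Math. Phys.}, 53:285--294, 1977.

\bibitem{KKP} T. Kim, S. Kwon and J. Park. A log-log upper bound on blow-up rates for the mass-critical half-wave equation. arXiv:2607.28192, 2026.

\bibitem{KLR} J. Krieger, E. Lenzmann and P. Rapha\"el. Nondispersive solutions to the $L^2$-critical half-wave equation. \emph{Arch. Ration. Mech. Anal.}, 209:61--129, 2013.

\bibitem{Lv} Z. Lv. Uniqueness of positive radial ground states for the massive pseudo-relativistic nonlinear Schr\"odinger equation. arXiv:2609.35030, 2026.

\bibitem{MRS} F. Merle, P. Rapha\"el and J. Szeftel. On collapsing ring blow-up solutions to the mass supercritical nonlinear Schr\"odinger equation. \emph{Duke Math. J.}, 163:369--431, 2014.

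\bibitem{ND} N. U. C. Nguyen and V. D. Dinh. Finite-time blow-up for the radial mass-critical fractional nonlinear Schr\"odinger equation. arXiv:2611.22003, 2026.

\bibitem{OT} T. Ogawa and Y. Tsutsumi. Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation. \emph{J. Differential Equations}, 92:317--330, 1991.

\bibitem{Ohta} M. Ohta. Strong instability of standing waves for nonlinear Schr\"odinger equations with harmonic potential. \emph{Funkcial. Ekvac.}, 61:135--143, 2018.

\bibitem{Park} J. Park. Finite-time blow-up for the mass-critical half-wave equation with negative energy. arXiv:2607.28194, 2026.

\bibitem{PS} L. E. Payne and D. H. Sattinger. Saddle points and instability of nonlinear hyperbolic equations. \emph{Israel J. Math.}, 22:273--303, 1975.

\bibitem{Stein} E. M. Stein. \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}. Princeton University Press, 1993.

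\end{thebibliography}
\end{document}
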